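\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{re}[thm]{Remark}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\LG}{\operatorname{LG}}
\newcommand{\Xk}{X^{\leq k}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{abstract}
Draisma and Kuttler proved that tensors of border rank at most $k$, of
any order and any sizes, are the common zeros of polynomials whose degree
is at most some number $d(k)$. We prove that $d(k)\leq(2k^2)^{2k^3}$ over
every infinite field, and that $d(k)\geq 2^{\Omega(k^2)}$ in characteristic
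zero. The exponent $2$ in the lower bound is sharp in two senses. For
tensors of any fixed order at least $18$ the optimal degree is
$2^{\Theta(k^2)}$. If inequations are allowed along with equations, then
the optimal degree for tensors of arbitrary order is $2^{k^{2+o(1)}}$.
\end{abstract}

\title{Degree bounds for the equations\\ of bounded-rank tensors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

Let $K$ be an infinite field. The \emph{rank} of an
$n_1\times\cdots\times n_p$-tensor over $K$ is the least number of pure
tensors that add up to it. The tensor has \emph{border rank} at most $k$ if
it lies in the Zariski closure $\Xk$ of the set of tensors of rank at most
$k$. Equations for $\Xk$ certify lower bounds in complexity theory and
serve as tests for models in algebraic statistics, so it is natural to ask
how large their degrees must be.

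Write $d(k,p)$ for the least $d$ such that, for all $n_1,\ldots,n_p$, the
set $\Xk$ is the zero set of polynomials of degree at most $d$, and put
$d(k):=\sup_p d(k,p)$. The main theorem of Draisma and Kuttler \cite{DK}
says that $d(k)$ is finite. Its proof uses Noetherianity up to symmetry
and yields no value for $d(k)$. In characteristic zero one has $d(1)=2$,
$d(2)=3$ \cite{LM,Raicu}, and $d(3)=4$ \cite{Qi}. The general lower bounds
collected in \cite{DK}, which come from \cite{LM,Strassen}, are linear in
$k$. Sam \cite{Sam} proved an ideal-theoretic analogue of the finiteness
theorem for symmetric tensors, again without a bound. We know of no
published upper bound on $d(k)$ for general $k$.

\begin{thm}[Main Theorem I]\label{thm:I}
Let $k\geq2$.
\begin{enumerate}
\item Over every infinite field,
\[ d(k)\leq(2k^2)^{2k^3}\qquad\text{and}\qquad
d(k,p)\leq(p+1)^{k(pk+1)}. \]
\item In characteristic zero, if $k\geq23$ and $p\geq18$, then
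\[ d(k,p)\geq2^{m(m-3)},\qquad\text{where } m=\lfloor(k+1)/12\rfloor. \]
\end{enumerate}
In particular, in characteristic zero $d(k,p)=2^{\Theta(k^2)}$ for each
fixed $p\geq18$.
\end{thm}

The upper bound on $d(k,p)$ is a routine application of B\'ezout's
theorem. The substance of the theorem is the bound that is uniform in $p$,
together with the lower bound. The uniform bound does not involve the
characteristic, in agreement with an expectation expressed in \cite{DK}.

A gap remains between the exponents $2$ and $3$, and we do not close it for
$d(k)$ itself. We do close it once inequations are admitted. Over an
algebraically closed field, say that a set is \emph{described in degree
$d$} if it is obtained from finitely many zero sets of polynomials of
degree at most $d$ by unions, intersections, and complements. Let
$b(k)\leq d(k)$ be the least degree in which $\Xk$ is described for all
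$p,n_1,\ldots,n_p$.

\begin{thm}[Main Theorem II]\label{thm:II}
Over every algebraically closed field, $b(k)\leq2^{O(k^2\log^2k)}$, with
an absolute implied constant. In characteristic zero the lower bound of
Main Theorem I also holds for $b(k)$, so that $b(k)=2^{k^{2+o(1)}}$.
\end{thm}

\begin{re}\label{re:Field}
The ideal of $\Xk$ is the kernel of a homomorphism of polynomial rings
defined over the prime field. Hence each of its graded pieces has a basis
over the prime field, and border rank is unchanged by extensions of
infinite fields. Upper bounds on $d(k,p)$ therefore descend from the
algebraic closure. From now on $K$ is algebraically closed, unless stated
otherwise.
\end{re}

The general Markov model on a tree is cut out by the conditions that the
flattenings at the internal vertices have border rank at most the number
of states \cite{AR,DKtree}. This gives the following effective form of the
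application in \cite{DK}.

\begin{cor}
For $k\geq2$, the $k$-state general Markov model on any phylogenetic tree
is cut out by equations of degree at most $(2k^2)^{2k^3}$.
\end{cor}

Here is the plan of the paper. Section~\ref{sec:Tensors} introduces
restrictions of tensors and states Main Theorem III, by which border rank
larger than $k$ is always visible in a restriction with
$\sum_i(n_i-1)<2k^2$. The colouring argument behind it is given in
Section~\ref{sec:Minimal}. In Section~\ref{sec:Frames} we cover $\Xk$ by
sets whose definition involves only $O(k^2\log k)$ non-linear unknowns,
and we eliminate those unknowns. In Section~\ref{sec:Completion} we find a
linear section of $\Xk$ that is a hypersurface of degree
$2^{\Omega(k^2)}$. Section~\ref{sec:Proofs} assembles the proofs of the
main theorems, and Section~\ref{sec:Two} discusses the remaining gap.

\section{Tensors, flattening, and restriction}\label{sec:Tensors}

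Let $V_1,\ldots,V_p$ be non-zero finite-dimensional vector spaces. For
$I\subseteq[p]:=\{1,\ldots,p\}$ put $V_I:=\bigotimes_{i\in I}V_i$. A
tensor $\omega\in V_{[p]}$ defines linear maps $V_I^*\to V_{[p]-I}$, its
\emph{flattenings}, whose ranks are lower bounds on its border rank. The
image $\omega(\xi)$ of $\xi\in V_I^*$ is the \emph{contraction} of
$\omega$ along $\xi$.

Non-zero subspaces $C_i\subseteq V_i^*$ determine a linear map
$V_{[p]}\to\bigotimes_iC_i^*$. We call both this map and the image of
$\omega$ a \emph{restriction}, and we call it \emph{proper} if some $C_i$
differs from $V_i^*$. Restrictions do not increase border rank. The
\emph{size} of $V_I$ is $\sum_{i\in I}(\dim V_i-1)$, and the size of a
restriction is that of its target. Restricting a factor to a line amounts
to contracting it, and such a factor does not contribute to the size.

\begin{thm}[Main Theorem III]\label{thm:III}
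Let $k\geq2$. Every tensor of border rank larger than $k$ has a
restriction of size at most $(2k+1)(k-1)$ whose border rank is larger than
$k$.
\end{thm}

In particular, one can take $p_0=(2k+1)(k-1)$ in \cite[Main Theorem
II]{DK}. For the degree bound it matters that the theorem controls the sum
of the dimensions, and not just the number of factors.

We need three lemmas. The first refines the Borel-fixed-point argument of
\cite[Section 4]{DK} by counting dimensions instead of factors.

\begin{lm}\label{lm:Inject}
For every subspace $W\subseteq V_I$ of dimension $w\geq1$, some
restriction of size at most $w-1$ is injective on $W$.
\end{lm}

\begin{proof}
Choose a basis $e_0,e_1,\ldots$ of each $V_i$. The closure of the orbit
of $W$ under $\prod_i\GL(V_i)$ in the Grassmannian contains a point $W_0$
fixed by the upper triangular matrices. Being torus-stable, $W_0$ is
spanned by the tensors $\bigotimes_ie_{a_i}$ with $a$ in a set $A$ of $w$
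words. Applying elementary matrices shows that $A$ is closed under
lowering letters.

Let $m_i$ be the largest letter that occurs in position $i$. Then $A$
contains the zero word and, for each $i$, exactly $m_i$ words with support
$\{i\}$. Hence $\sum_im_i\leq w-1$. The restriction to the coordinates
$0,\ldots,m_i$ in factor $i$ is injective on $W_0$. Injectivity is an open
condition, so this restriction is injective on some translate $gW$. Now
compose with $g$.
\end{proof}

If $\dim V_I\geq k$, let $\mathcal S_I\subseteq\Gr(k,V_I)$ be the closure
of the set of spans of $k$ linearly independent pure tensors. The next
lemma is standard; compare \cite{BL}.

\begin{lm}\label{lm:Spans}
\begin{enumerate}
\item Suppose that $\dim V_{[p]-j}\geq k$. Then $\omega\in\Xk$ if and only
if $\omega(V_j^*)\subseteq E$ for some $E\in\mathcal S_{[p]-j}$.
\item If $E\in\mathcal S_I$ and $J\subseteq I$, then the contractions of
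elements of $E$ along elements of $V_J^*$ span a space of dimension at
most $k$.
\end{enumerate}
\end{lm}

\begin{proof}
The pairs $(E,\omega)$ with $\omega\in V_j\otimes E$ form a vector bundle
over the projective variety $\mathcal S_{[p]-j}$. Its image in $V_{[p]}$
is closed and contains all tensors of rank at most $k$, and a dense part
of the bundle maps to such tensors. This proves (1). The condition in (2)
is closed and holds for spans of $k$ pure tensors.
\end{proof}

\begin{lm}\label{lm:Bezout}
If a map from a dense open subset of $K^a$ to an affine or projective
space is given by polynomials of degree at most $\delta$, where
$\delta\geq1$, then the closure $Z$ of its image has degree at most
$\delta^a$. Moreover, $Z$ is the zero set of polynomials of degree at most
$\delta^a$.
\end{lm}

\begin{proof}
The map is still dominant on a general affine subspace of dimension
$z=\dim Z$. Pulling back $z$ general hyperplanes to that subspace gives
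$z$ equations of degree at most $\delta$ with at least $\deg Z$ isolated
solutions, so $\deg Z\leq\delta^z$. An irreducible variety is the zero set
of polynomials of degree at most its own degree
\cite[Proposition 3]{Heintz}.
\end{proof}

\section{Minimal tensors}\label{sec:Minimal}

Fix $k\geq2$. Call $\omega\in V_{[p]}$ \emph{minimal} if its border rank
is larger than $k$, while all its proper restrictions have border rank at
most $k$.

\begin{prop}\label{prop:Minimal}
If $V_{[p]}$ contains a minimal tensor $\omega$, then $\dim V_j\leq k+1$
for all $j$, and the size of $V_{[p]}$ is at most $(2k+1)(k-1)$.
\end{prop}

\begin{proof}
We may discard the factors of dimension $1$. For $J\subseteq[p]$ let
$W_J\subseteq V_J$ be the image of the flattening $V_{[p]-J}^*\to V_J$.
We have $W_{\{j\}}=V_j$, since otherwise a projection of $V_j$ onto
$W_{\{j\}}$ would give a proper restriction with the same border rank. If
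$\dim V_j\geq k+2$, then restricting $V_j^*$ to a hyperplane would leave a
flattening of rank larger than $k$. This proves the first assertion.

Suppose first that $\dim W_J>k$ for some $J$. Apply Lemma~\ref{lm:Inject}
to a $(k+1)$-dimensional subspace of $W_J$. This restricts the factors in
$J$ to size at most $k$ and keeps the rank of the flattening larger than
$k$. Then do the same with the factors in $[p]-J$. By minimality,
$V_{[p]}$ has size at most $2k\leq(2k+1)(k-1)$. So from now on assume that
$\dim W_J\leq k$ for all $J$.

Fix $j\in[p]$. For each $J\ni j$, consider the hyperplanes
$H\subseteq V_j^*$ such that restricting factor $j$ to $H$ is injective on
$W_J$. They form an open set. Choose a hyperplane $H_j$ that lies in each
of these finitely many open sets that is non-empty.

We have $\dim V_{[p]-j}>k$, because otherwise $\omega$ would have rank at
most $k$. By minimality and Lemma~\ref{lm:Spans}(1), there is an
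$E_j\in\mathcal S_{[p]-j}$ containing $\omega(H_j)$. Pick
$y_j\in V_j^*-H_j$. By the same lemma $\omega(y_j)\notin E_j$, so that
\[ F_j:=E_j+K\omega(y_j) \]
has dimension $k+1$. Lemma~\ref{lm:Inject} gives a restriction of size at
most $k$ that is injective on $F_j$, and it restricts all but at most $k$
factors to lines. Hence there is a set $I_j\subseteq[p]-j$ with
$|I_j|\leq k$ and the following property: for every set $J'$ disjoint from
$I_j\cup\{j\}$, contraction along some pure tensor in $V_{J'}^*$ is
injective on $F_j$.

\smallskip
\emph{Claim. If $j\in J$ and $J\cap I_j=\emptyset$, then no restriction of
factor $j$ to a hyperplane is injective on $W_J$.}
\smallskip

Let $c$ be a contraction of the factors in $J-j$ that is injective on
$F_j$. Then $c(E_j)$ has dimension $k$. By Lemma~\ref{lm:Spans}(2) it
therefore contains all contractions of elements of $E_j$ along
$V_{J-j}^*$. Hence
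\[ \omega(H_j\otimes V_{J-j}^*)\subseteq c(E_j). \]
On the other hand, $c(\omega(y_j))$ lies in $\omega(V_J^*)$ and not in
$c(E_j)$. So restricting to $H_j$ lowers the rank of the flattening along
$J,[p]-J$, which means that it is not injective on $W_J$. The claim
follows from the choice of $H_j$.

Now form the graph on $[p]$ in which each $j$ is joined to the elements of
$I_j$. A subgraph on $s$ vertices has at most $ks$ edges, and hence has a
vertex of degree at most $2k$. By induction the graph has a proper
colouring with $2k+1$ colours.

Let $J$ be a colour class. By Lemma~\ref{lm:Inject}, some restriction of
$V_J$ of size at most $k-1$ is injective on $W_J$. If it were proper, it
would factor through the restriction of some factor $j\in J$ to a
hyperplane, contrary to the claim. So $V_J$ itself has size at most $k-1$.
Summing over the colours completes the proof.
\end{proof}

\section{Frames and elimination}\label{sec:Frames}

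Our goal in this section is the following result.

\begin{prop}\label{prop:Described}
Suppose that $k\geq2$, that $2\leq p\leq2k^2$, and that $\dim V_i\geq k$
for all $i$. Then $\Xk\subseteq V_{[p]}$ is described in degree
$2^{O(k^2\log^2k)}$.
\end{prop}

We will write a tensor as a product of $k\times k$-matrices, as in the
tensor-train format \cite{Oseledets}. To find the matrices we take
simultaneous limits of the spans of all partial products of $k$ pure
tensors. This device comes from border apolarity \cite{BB}; see \cite{JJ}
for a related construction. The additional point here is that, in a
suitable order, the $j$-th factor needs only about $k/j$ coordinates.

Put $c_j:=1+\lfloor(k-1)/j\rfloor$. A \emph{frame} $\tau$ consists of
\begin{itemize}
\item an ordering of the factors, which we take to be $1,\ldots,p$ in the
notation;
\item linear functions $x_{j,1},\ldots,x_{j,c_j}\in V_j^*$ for each $j$;
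and
\item a list of $k$ distinct words in $[c_1]\times\cdots\times[c_j]$ for
each $j$.
\end{itemize}
Let $\theta_j:V_{[j]}\to K^k$ be the map whose coordinates are
$x_{1,a_1}\otimes\cdots\otimes x_{j,a_j}$, for $a$ in the $j$-th list.

Given scalars $z_{i,a,l}$ with $i\in[p]$, $a\in[c_i]$, $l\in[k]$, let $g_j$
be the $k\times k$-matrix with entries $\prod_{i\leq j}z_{i,a_i,l}$. Its
rows are labelled by the words $a$ in the $j$-th list and its columns by
$l$. For general $z$ all $g_j$ are invertible, since the words in each list
are distinct. In that case set
\[ H_j:=\{g_{j-1}Dg_j^{-1}\mid D\text{ diagonal}\}\in\Gr(k,K^{k\times k}),
\qquad j=2,\ldots,p. \]
Let $B_\tau$ be the closure of the set of all such tuples
$(H_2,\ldots,H_p)$, placed in projective space by the Pl\"ucker and Segre
embeddings.

Scaling the vector $(z_{i,a,l})_a$ for fixed $i,l$ does not change any
$H_j$, so we may put $z_{i,1,l}=1$. The number of remaining parameters is
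\[ N:=k\sum_j(c_j-1)\leq k^2(1+\ln k). \]
Replacing inverses by adjugates, we find a basis of $H_j$ whose entries
have degree at most $kp$ in $z$. By Lemma~\ref{lm:Bezout}, the irreducible
variety $B_\tau$ satisfies
\begin{equation}\label{eq:B}
\dim B_\tau\leq N,\qquad\deg B_\tau\leq(k^2p^2)^N.
\end{equation}

For $\omega\in V_{[p]}$ put
$\omega_j:=(\theta_j\otimes\id)\omega\in K^k\otimes V_{[p]-[j]}$. Matrices
act on $\omega_j$ through the factor $K^k$. Let $X_\tau$ be the set of all
$\omega$ such that
\begin{enumerate}
\item[(i)] $\omega=(\iota\otimes\id)\omega_1$ for some linear map
$\iota:K^k\to V_1$; and
\item[(ii)] for some $(H_2,\ldots,H_p)\in B_\tau$ we have
$\omega_{j-1}(y)\in H_j\omega_j$ for all $j\geq2$ and all $y\in V_j^*$.
\end{enumerate}

\begin{lm}\label{lm:Cover}
The variety $\Xk$ is the union of finitely many of the sets $X_\tau$.
\end{lm}

\begin{proof}
Let $\omega\in X_\tau$. Choose linear maps $h_j:V_j^*\to H_j$ with
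$\omega_{j-1}(y)=h_j(y)\omega_j$. Then
\[ \omega(y_2\otimes\cdots\otimes y_p)
=\iota\,h_2(y_2)\cdots h_p(y_p)\,\omega_p. \]
Keep $\iota$ and $\omega_p$ fixed, and let the data $(H_j,h_j)_j$ vary.
They form a vector bundle over $B_\tau$. On a dense subset of it we have
$h_j(y)=g_{j-1}D_j(y)g_j^{-1}$ with $D_j(y)$ diagonal. There the
right-hand side equals $\iota g_1D_2(y_2)\cdots D_p(y_p)g_p^{-1}\omega_p$,
which defines a tensor of rank at most $k$. Hence $X_\tau\subseteq\Xk$.

For the converse, take vectors $v_{i,1},\ldots,v_{i,k}\in V_i$ that are
linearly independent for each $i$. Put
$\omega=\sum_l\bigotimes_iv_{i,l}$, and for $\emptyset\neq I\subseteq[p]$
let $E_I$ be the span of the $k$ tensors $\bigotimes_{i\in I}v_{i,l}$. Let
$Z^\circ$ be the set of all resulting points $(\omega,(E_I)_I)$, and let
$Z$ be its closure in $V_{[p]}\times\prod_I\Gr(k,V_I)$. Then $Z$ maps onto
$\Xk$. The closed conditions
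\[ \omega\in E_I\otimes V_{[p]-I},\qquad
E_I\subseteq E_{I-j}\otimes V_j\quad(j\in I,\ |I|\geq2) \]
hold on all of $Z$. Let $Z_\tau\subseteq Z$ be the open subset on which
each $\theta_j$ restricts to an isomorphism $E_{[j]}\to K^k$.

We claim that the $Z_\tau$ cover $Z$. Given a point of $Z$, number the
factors from last to first, as follows. Suppose that the set $I$ of
factors not yet numbered has $j$ elements. By Lemma~\ref{lm:Inject}, a
restriction of size at most $k-1$ is injective on $E_I$. Some factor
contributes at most $(k-1)/j$ to that size, and we give it the number $j$.
Restricting this factor alone to a suitable $C_j\subseteq V_j^*$ of
dimension $c_j$ is then injective on $E_{[j]}$. By induction on $j$, the
composition
\[ E_{[j]}\to E_{[j-1]}\otimes C_j^*\to C_1^*\otimes\cdots\otimes C_j^* \]
is injective. Let the $x_{j,a}$ be a basis of $C_j$. For each $j$ we can
now select $k$ words for which $\theta_j$ is bijective on $E_{[j]}$. This
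proves the claim, and finitely many $Z_\tau$ suffice because $Z$ is
Noetherian.

It remains to see that $Z_\tau$ maps into $X_\tau$. Condition (i) holds
with $\iota=(\theta_1|_{E_{[1]}})^{-1}$. For $y\in V_j^*$, the matrix
\[ h_j(y):=\theta_{j-1}\circ(\id\otimes y)\circ(\theta_j|_{E_{[j]}})^{-1} \]
is a regular function on $Z_\tau$, and $\omega_{j-1}(y)=h_j(y)\omega_j$.
On $Z^\circ\cap Z_\tau$ we have
$h_j(y)=g_{j-1}\operatorname{diag}(y(v_{j,l}))_l\,g_j^{-1}$, where
$z_{i,a,l}=x_{i,a}(v_{i,l})$. So on this dense subset there is a point of
$B_\tau$ with $h_j(V_j^*)\subseteq H_j$ for all $j$. Since $B_\tau$ is
projective, that condition is closed, and it holds on all of $Z_\tau$.
\end{proof}

To eliminate the point of $B_\tau$ we use a perturbed resultant, a method
familiar from effective elimination theory \cite{Canny}.

\begin{lm}\label{lm:Elim}
Let $B\subseteq\PP^r$ be irreducible of dimension $n$ and degree $e$. Let
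$f_1,\ldots,f_q,g$ be forms of degree $\delta\geq1$ on $\PP^r$ whose
coefficients are polynomials of degree at most $\gamma$ in a vector
$\omega$. Then the set of $\omega$ for which
$f_1=\cdots=f_q=0,\ g\neq0$ has a solution on $B$ is described in degree
$(n+1)\gamma e\delta^n$.
\end{lm}

\begin{proof}
Let $R$ be the Chow form of the $\delta$-th Veronese image of $B$. It is a
polynomial in $n+1$ forms of degree $\delta$, has degree $e\delta^n$ in
each of them, and vanishes exactly when they have a common zero on $B$.
Let $h_0,\ldots,h_n$ be forms of degree $\delta$, and let
$\phi_0,\ldots,\phi_n$ be linear combinations of the $f_i$, all with
independent indeterminate coefficients. For $s=0,\ldots,n$ set
\[ R_s:=R(h_1,\ldots,h_s,\ \phi_{s+1}+th_{s+1},\ldots,\phi_n+th_n,\
h_0+ug+v\phi_0). \]
Expand the $R_s$ in $t,u,v$ and the other indeterminates. The coefficients
are finitely many polynomials in $\omega$ of degree at most
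$(n+1)\gamma e\delta^n$. It suffices to show that solvability depends only
on which of them vanish at $\omega$.

Fix $\omega$, and let $Z\subseteq B$ be the zero set of the $f_i$. Let $L$
be an algebraic closure of the field generated over $K$ by the
indeterminates in $h_i,\phi_i$ for $i\geq1$. The first $n$ arguments of
$R_s$ are generic forms. So they have finitely many common zeros $b_i$ on
$B$ over an algebraic closure of $L((t))$. Up to a non-zero scalar, $R_s$
is the product of the values of its last argument at the $b_i$, each
repeated with a positive multiplicity. Let $\bar b_i\in B(L)$ be the limit
of $b_i$ at $t=0$. The indeterminates in $h_0$ and $\phi_0$ are
independent over $L$. Hence $h_0(\bar b_i)\neq0$, and $\phi_0(\bar b_i)=0$
if and only if $\bar b_i\in Z$. The lowest non-zero coefficient of $R_s$
with respect to $t$ is therefore a non-zero scalar times
\[ \prod_i\bigl(h_0(\bar b_i)+ug(\bar b_i)+v\phi_0(\bar b_i)\bigr). \]
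Its total degree in $u,v$ exceeds its degree in $v$ exactly when some
$\bar b_i$ lies in $Z$ and has $g(\bar b_i)\neq0$. Both degrees can be
read off from the set of vanishing coefficients of $R_s$.

If such a $\bar b_i$ exists for some $s$, then the system is solvable over
$L$, and hence over $K$. Conversely, suppose that $Z$ has a component $Z'$
on which $g$ does not vanish identically, and take $s=\dim Z'$. The
generic forms $h_1,\ldots,h_s$ have an isolated zero $b$ on $Z'$ that lies
on no other component of $Z$ and has $g(b)\neq0$. On $B-Z$ the $f_i$ have
no base points, so $h_1,\ldots,h_s,\phi_{s+1},\ldots,\phi_n$ have only
finitely many common zeros there. Thus $b$ is an isolated zero of these
$n$ forms on $B$. The $n$ perturbed forms cut out a subset of
$B\times\mathbb A^1$ whose components through $(b,0)$ have dimension at
least $1$, and so do not lie in the fibre $t=0$. Hence $b$ is one of the
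$\bar b_i$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Described}]
By Lemma~\ref{lm:Cover} it suffices to describe $X_\tau$. Condition (i)
says that the flattenings of $\omega$ and $\omega_1$ along the first
factor have the same rank. This is decided by minors of size at most
$k+1$.

For (ii), choose a Pl\"ucker coordinate $\pi_j$ of $H_j$ for each $j$.
Where $\pi_j\neq0$, the space $H_j$ has a basis whose entries are linear
in its Pl\"ucker coordinates. Let $A_j$ be the matrix with the $k$ columns
$h\omega_j$, for $h$ in this basis. Let $A_j'$ be obtained by appending
the columns $\omega_{j-1}(y)$, for $y$ in a basis of $V_j^*$. We need
$\rk A_j=\rk A_j'$. This means that for some $s\leq k$ an $s\times s$-minor
$\mu_j$ of $A_j$ is non-zero, while all $(s+1)\times(s+1)$-minors of
$A_j'$ vanish.

Thus (ii) holds if and only if one of finitely many systems has a solution
on $B_\tau$, where each system consists of equations and the single
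inequation $\prod_j\pi_j\mu_j\neq0$. After multiplying by powers of the
$\pi_j$, all polynomials involved have degree exactly $k+1$ in the
Pl\"ucker coordinates of each $H_j$. So Lemma~\ref{lm:Elim} applies with
$\delta=k+1$ and $\gamma=p(k+1)$. By \eqref{eq:B}, the resulting degree is
at most
\[ (N+1)\,p(k+1)\,\bigl(k^2p^2(k+1)\bigr)^N=2^{O(k^2\log^2k)}.\qedhere \]
\end{proof}

\section{The completion hypersurface}\label{sec:Completion}

In this section $K=\CC$. Given $\mathbf n=(n_1,\ldots,n_q)$, let
$U=U_1\oplus\cdots\oplus U_q$ with $U_i=\CC^{n_i}$, and view $S^2U$ as a
space of symmetric block matrices. Let $L$ be the subspace where the
diagonal blocks are zero, and let $\pi:S^2U\to L$ erase the diagonal
blocks. Write $t(c):=c(c+1)/2$. The matrices of corank at least $c$ form
an irreducible variety $\Sigma_c\subseteq S^2U$ of codimension $t(c)$. Set
\[ Y(c;\mathbf n):=\overline{\pi(\Sigma_c)}\subseteq L. \]
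When all $n_i$ equal $1$, this is the variety of factor analysis
\cite{DSS}. We will use the two cases
\begin{equation}\label{eq:Cases}
(c;\mathbf n)=(3m+1;\ m^9)\qquad\text{and}\qquad
(c;\mathbf n)=(4m+1;\ m^{14},(m-1)^2),
\end{equation}
where $m\geq2$ and exponents denote repetition. In both cases
$\sum_it(n_i)=t(c)-1$, so that $\dim\Sigma_c=\dim L-1$.

\begin{prop}\label{prop:Hyper}
In the second case of \eqref{eq:Cases}, $Y=Y(c;\mathbf n)$ is an
irreducible hypersurface of degree at least $2^{m(m-3)}$. For every
$k\geq12m-1$ there is an affine-linear map $C\mapsto\omega_C$, defined
over $\QQ$, from $L$ to a space of tensors of order $18$, such that
$\omega_C\in\Xk$ if and only if $C\in Y$.
\end{prop}

We begin by counting completions. Let $P_\lambda$ and $Q_\lambda$ be
Schur's $P$- and $Q$-functions, indexed by strict partitions, and write
$P_\mu P_\nu=\sum_\lambda f^\lambda_{\mu\nu}P_\lambda$. We use the
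following known facts.
\begin{itemize}
\item The $f^\lambda_{\mu\nu}$ are non-negative integers
\cite{Stembridge}.
\item The ring homomorphism $Q_i\mapsto\sum_{a+b=i}Q_a\otimes Q_b$ sends
$Q_\lambda$ to $\sum_{\mu,\nu}f^\lambda_{\mu\nu}Q_\mu\otimes Q_\nu$.
Moreover, $\sum_\nu f^\lambda_{\mu\nu}Q_\nu$ is the generating function of
the marked shifted tableaux of shape $\lambda/\mu$
\cite[III.5 and III.8]{Macdonald}.
\item Let $\LG(n)$ be the Grassmannian of Lagrangian subspaces of
$\CC^{2n}$, with tautological bundle $\mathcal U$, and put
$\rho(n):=(n,n-1,\ldots,1)$. There is a ring homomorphism with
$Q_i\mapsto c_i(\mathcal U^*)$. It sends $Q_\lambda$ to the Schubert class
of $\lambda$ if $\lambda\subseteq\rho(n)$, and to zero otherwise
\cite{Pragacz}. In particular, $Q_{\rho(c)}$ gives the class of the
Lagrangians that meet a fixed one in dimension at least $c$, and
$Q_{\rho(n)}$ gives the class of a point.
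\end{itemize}

\begin{lm}\label{lm:Count}
If $\sum_it(n_i)=t(c)$, then the number of preimages in $\Sigma_c$ of a
general point of $L$ is the coefficient $\kappa(c;\mathbf n)$ of
$P_{\rho(c)}$ in $\prod_iP_{\rho(n_i)}$.
\end{lm}

\begin{proof}
For a general symmetric matrix $C$, we must count the block-diagonal
symmetric matrices $D$ for which $C-D$ has corank at least $c$. That
corank is the dimension of the intersection of the graphs of $C$ and $D$.
The graph of $C$ is a general point of $\LG(\dim U)$. The graphs of the
matrices $D$ form a dense open subset of
$G:=\prod_i\LG(n_i)\subseteq\LG(\dim U)$. By Kleiman's transversality
theorem \cite{Kleiman}, the desired number is the degree of the class of
$Q_{\rho(c)}$ on $G$. On $G$ the bundle $\mathcal U$ is the direct sum of
the tautological bundles of the factors. By Whitney's formula, that degree
is the coefficient of $\bigotimes_iQ_{\rho(n_i)}$ in the iterated
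coproduct of $Q_{\rho(c)}$, which is $\kappa(c;\mathbf n)$.
\end{proof}

To turn such a count into the degree of a hypersurface, we need $\pi$ to
be generically injective on $\Sigma_c$. As in the theory of weak
defectivity \cite{CC}, this will follow from a study of tangent
hyperplanes.

\begin{lm}\label{lm:Quadric}
In both cases of \eqref{eq:Cases}, there is up to scaling exactly one
non-zero quadratic form on $\CC^c$ that vanishes on general subspaces of
dimensions $n_1,\ldots,n_q$. This form is non-degenerate.
\end{lm}

\begin{proof}
There are $t(c)-1$ linear conditions, so a non-zero form exists. Since
every pencil has a degenerate member, it suffices to exclude forms of rank
$r$ with $1\leq r<c$. These form a cone of dimension
$\Delta_r:=r(2c-r+1)/2\leq t(c)-1$.

Fix such a form. An isotropic subspace of dimension $n$ maps, modulo the
radical, onto an isotropic subspace of some dimension $u\leq\min(n,r/2)$.
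The subspaces with given $u$, if there are any, form a family of dimension
$u(r-u)-t(u)+n(c-r-n+u)$. Its codimension in $\Gr(n,\CC^c)$ is
\[ \psi_n(u)=t(u)+(n-u)(r-u). \]
If $r\geq2m$, then $\psi_n(u)\geq t(u)+(n-u)n\geq t(n)$ for all $n\leq m$.
So the $q$ codimensions add up to at least $t(c)-1\geq\Delta_r$. If
$r<2m$, then $\psi_m$ is decreasing on the interval $[0,r/2]$, and hence
$\psi_m(u)\geq\psi_m(r/2)=r(4m-r+2)/8$. The subspaces of dimension $m$
alone then contribute at least
\[ \Delta_r+\frac r8(12m+6-5r)\qquad\text{or}\qquad
\Delta_r+\frac r8(24m+16-10r), \]
in the first or the second case respectively. Both numbers exceed
$\Delta_r$.

Forms of rank $r$ up to scaling have only $\Delta_r-1$ parameters. Hence
the tuples of subspaces on which such a form vanishes are not dense.
\end{proof}

\begin{lm}\label{lm:Degree}
In both cases of \eqref{eq:Cases}, $Y=Y(c;\mathbf n)$ is an irreducible
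hypersurface, and $\deg Y\geq\kappa(c;\mathbf n,1)\geq1$.
\end{lm}

\begin{proof}
Let $S\in\Sigma_c$ be general, with kernel $N\subseteq U^*$. The conormal
space of $\Sigma_c$ at $S$ is $S^2N$. So the annihilator of
$\pi(T_S\Sigma_c)$ consists of the elements of $S^2N$ with zero diagonal
blocks. These are the quadratic forms on $N^*$ that vanish on the images
of the $U_i$, and those images are general subspaces of dimensions $n_i$.
By Lemma~\ref{lm:Quadric}, the annihilator is spanned by a single matrix
$A$, whose column space is $N$. Hence $Y$ is a hypersurface.

A general point of $Y$ is smooth, and all its preimages are general in the
sense just used. Its tangent hyperplane determines $A$ up to scaling, and
hence determines $N$. Two preimages thus differ by a block-diagonal matrix
that annihilates $N$. Since $N$ surjects onto each $U_i^*$, that matrix is
zero. So $\pi$ is injective on a dense open subset
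$\Sigma^\circ\subseteq\Sigma_c$.

Now add a block of size $1$. By Schur complements, the matrices
\[ \begin{bmatrix}S+\alpha ww^T&w\\ w^T&\alpha^{-1}\end{bmatrix},
\qquad S\in\Sigma^\circ,\ w\in U,\ \alpha\in\CC^*, \]
form a dense open subset of the new variety of matrices of corank at least
$c$. Its complement has dimension less than $\dim(L\times U)$. By
Lemma~\ref{lm:Count}, the general fibre of the map
\[ (S,w,\alpha)\mapsto(\pi(S+\alpha ww^T),w)\in L\times U \]
therefore has $\kappa(c;\mathbf n,1)$ points. The differential of this map
is surjective at a general point, because $w^TAw\neq0$ there. Hence
$\kappa(c;\mathbf n,1)\geq1$. Since $\pi$ is injective on $\Sigma^\circ$,
distinct points in the fibre over a general $(C,w)$ have distinct values
of $\alpha$. They give distinct points of $Y$ on the line
$\{C-\alpha\,\pi(ww^T)\}$, which is not contained in $Y$.
\end{proof}

\begin{lm}\label{lm:Estimate}
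We have $\kappa(4m+1;\ m^{14},(m-1)^2,1)\geq2^{m(m-3)}$.
\end{lm}

\begin{proof}
Let $\lambda=(4m+1,\ldots,3m+2)$ consist of the first $m$ rows of
$\rho(4m+1)$. The shifted skew shape $\rho(4m+1)/\lambda$ is the shifted
diagram of $\rho(3m+1)$, so that
$f^{\rho(4m+1)}_{\lambda,\rho(3m+1)}=1$. By the first case of
Lemma~\ref{lm:Degree}, $P_{\rho(3m+1)}$ occurs in $P_{\rho(m)}^9P_1$. As
all structure constants are non-negative, it suffices to bound from below
the coefficient $\beta$ of $P_\lambda$ in $P_{\rho(m)}^5P_{\rho(m-1)}^2$.

Specialise to $m$ variables, and put $\chi:=\prod_{i<j}(x_i+x_j)$ and
$e:=x_1\cdots x_m$. Then $P_\mu$ vanishes if $\mu$ has more than $m$
parts. The other $P$-functions are $P_{\rho(m-1)+\nu}=\chi s_\nu$, where
$s_\nu$ is a Schur polynomial \cite[III.8]{Macdonald}. Our product becomes
$\chi^7e^5$, and $P_\lambda$ becomes $\chi e^{3m+2}$. So $\beta$ is the
coefficient of the Schur polynomial $e^{3m+2}$ in $\chi^6e^5$. When all
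$|x_j|=1$ we have $\chi^6e^5=|\chi|^6e^{3m+2}$. Orthonormality of the
Schur polynomials gives
\[ \beta=\frac1{m!}\int\prod_{i<j}|x_i-x_j|^2|x_i+x_j|^6, \]
where we integrate over the torus against its Haar probability measure.

Keep only the region where all arguments lie in $[0,\pi/2]$. If
$\vartheta$ is the angle between $x_i$ and $x_j$, then
$0\leq\cos\vartheta\leq1$ there, and
\[ |x_i+x_j|^4=4(1+\cos\vartheta)^2\geq16\cos^2\vartheta
=4|x_i^2+x_j^2|^2. \]
So each factor of the integrand is at least $4|x_i^4-x_j^4|^2$. Substitute
$y_j=x_j^4$ and use $\int\prod_{i<j}|y_i-y_j|^2=m!$. This yields
$\beta\geq4^{m(m-1)/2}\,4^{-m}=2^{m(m-3)}$.
\end{proof}

It remains to express membership in $Y$ by border rank. A different
reduction, from matrix completion to ordinary tensor rank, appears in
\cite{Derksen}.

\begin{proof}[Proof of Proposition~\ref{prop:Hyper}]
The first assertion follows from Lemmas~\ref{lm:Degree}
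and~\ref{lm:Estimate}. We have $\dim U=16m-2$, so $\Sigma_c$ consists of
the matrices of rank at most $r:=12m-3$. Put $s:=k-r\geq2$. Let $U_{17}$
and $U_{18}$ have bases $a_1,\ldots,a_{s-1}$ and $b_1,\ldots,b_{s-1}$, and
set $V_i:=\CC\cdot1\oplus U_i$ for $i\in[18]$. We write tensors in
$V_{[18]}$ as polynomials, omitting factors $1$. For $u=\sum_iu_i$ with
$u_i\in U_i$, let $e(u)$ denote the pure tensor $\bigotimes_i(1+u_i)$. For
$C\in L$, with blocks $C_{ij}\in U_i\otimes U_j$, define
\[ \omega_C:=\sum_{i<j\leq16}C_{ij}+a_1+b_1+\sum_{i=2}^{s-1}a_ib_i. \]

Suppose that $C=\pi(\sum_{l=1}^rv_lv_l^T)$. Let $v_{r+1},\ldots,v_{k-2}$
be the vectors $a_i+b_i$ with $i\geq2$, and put $v:=\sum_{l=1}^{k-2}v_l$.
Following Coppersmith and Winograd \cite{CW}, consider
\[ \eps^{-2}\sum_{l=1}^{k-2}\bigl(e(\eps v_l)-e(0)\bigr)
-\eps^{-3}\bigl(e(\eps^2v-\eps^3(a_1+b_1))-e(0)\bigr). \]
This tensor has rank at most $k$. The two terms $\eps^{-1}v$ cancel, and
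what remains is $\omega_C+O(\eps)$. Taking closures, we find that
$\omega_C\in\Xk$ for all $C\in Y$.

Conversely, suppose that $\omega_C\in\Xk$. Then $\omega_C$ is the
Euclidean limit of a sequence of tensors $\sum_{l=1}^k\lambda_le(u^{(l)})$,
because such sums form a dense constructible subset of $\Xk$. To each of
them attach the symmetric matrix
\[ \sum_{l=1}^k\lambda_l\begin{bmatrix}1\\u^{(l)}\end{bmatrix}
\begin{bmatrix}1\\u^{(l)}\end{bmatrix}^T
\in S^2(\CC\oplus U_1\oplus\cdots\oplus U_{18}), \]
which has rank at most $k$. Every entry outside the blocks $S^2U_i$ is a
coordinate of the tensor, and hence converges. Reorder the matrix as
$\left[\begin{smallmatrix}S&B\\B^T&A\end{smallmatrix}\right]$, where $S$
belongs to $U_1\oplus\cdots\oplus U_{16}$ and $A$ to
$\CC\oplus U_{17}\oplus U_{18}$. Then $\pi(S)\to C$ and $B\to0$.

The submatrix of $A$ with rows $1,a_1,\ldots,a_{s-1}$ and columns
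$1,b_1,\ldots,b_{s-1}$ tends to a permutation matrix. So although $A$ may
be unbounded, it eventually has at least $s$ singular values that are at
least $1/2$. By Takagi's factorisation of complex symmetric matrices,
there is a matrix $R$ with $s$ columns, orthonormal for the Hermitian
inner product, such that $D:=R^TAR$ is diagonal with entries at least
$1/2$. The matrix
$\left[\begin{smallmatrix}S&BR\\R^TB^T&D\end{smallmatrix}\right]$ has rank
at most $k$. Hence its Schur complement
\[ S-BRD^{-1}R^TB^T \]
is symmetric of rank at most $k-s=r$. The subtracted term tends to zero,
so the images of these matrices under $\pi$ tend to $C$. Therefore
$C\in Y$.
\end{proof}

\section{Proofs of main theorems}\label{sec:Proofs}

\begin{proof}[Proof of Main Theorem III]
Among the restrictions of border rank larger than $k$, choose one of least
size. It is minimal, and Proposition~\ref{prop:Minimal} applies.
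\end{proof}

\begin{proof}[Proof of Main Theorem I]
By Remark~\ref{re:Field}, for (1) we may take $K$ algebraically closed.
Let $\omega\notin\Xk$, and let $\omega'$ be a minimal restriction of it.
Say that $\omega'$ has size $s$ and has $q$ factors of dimension at least
$2$. In this format $\Xk$ is the closure of the set of tensors
$\sum_{l=1}^k\lambda_l\bigotimes_iv_{i,l}$ in which each $v_{i,l}$ has
first coordinate $1$. This parametrisation has $k(s+1)$ parameters and
degree $q+1$. By Lemma~\ref{lm:Bezout}, some polynomial of degree at most
$(q+1)^{k(s+1)}$ vanishes on $\Xk$ but not at $\omega'$. Composing it with
the restriction gives a polynomial of no larger degree that vanishes on
$\Xk$ but not at $\omega$. Proposition~\ref{prop:Minimal} gives
$q+1\leq s+1\leq2k^2$, as well as $s\leq pk$, and clearly $q\leq p$. This
proves both upper bounds.

For (2), let $K$ be any field of characteristic zero. The objects in
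Proposition~\ref{prop:Hyper} are defined over $\QQ$, so the proposition
holds over the algebraic closure of $K$. Apply it with
$m=\lfloor(k+1)/12\rfloor\geq2$, adding one-dimensional factors if $p>18$.
If $f$ vanishes on $\Xk$ and has degree less than $2^{m(m-3)}$, then
$C\mapsto f(\omega_C)$ vanishes on $Y$ and has degree less than $\deg Y$.
Hence it is identically zero. So for a rational point $C\notin Y$, all
such $f$ vanish at the tensor $\omega_C\notin\Xk$.
\end{proof}

\begin{proof}[Proof of Main Theorem II]
By Main Theorem III, $\Xk$ is an intersection of preimages, under linear
maps, of the corresponding varieties for tensors with at most $2k^2$
factors. By Noetherianity, finitely many of these preimages suffice.
Embedding the factors into larger spaces does not change border rank, so
we may assume that they all have dimension at least $k$. The upper bound
now follows from Proposition~\ref{prop:Described}.

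Next, in characteristic zero, suppose that $\Xk$ were described by
finitely many polynomials of degree less than $2^{m(m-3)}$. Pull them back
along $C\mapsto\omega_C$. Each pull-back either is identically zero or
does not vanish on the irreducible hypersurface $Y$. So the same
polynomials vanish at a general point of $Y$ as at a general point of $L$.
This is impossible, since the first point gives a tensor in $\Xk$ and the
second does not.
\end{proof}

\section{Exponent two?}\label{sec:Two}

Our results suggest the following statement, which we have not been able
to prove.

\begin{conj}
In characteristic zero, $d(k)=2^{k^{2+o(1)}}$.
\end{conj}

By Main Theorem I, the corresponding statement holds for $d(k,p)$ whenever
$18\leq p\leq k^{o(1)}$. The method of Section~\ref{sec:Completion} cannot
refute the conjecture. Indeed, by the last proof, if an affine subspace is
not contained in $\Xk$, then every irreducible hypersurface in it that
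lies in $\Xk$ has degree at most $b(k)$.

The conjecture would follow if the size bound in Main Theorem III could be
lowered to $k^{1+o(1)}$. Another route would be to convert the description
of Section~\ref{sec:Frames} into equations. The difficulty there is that
the sets $X_\tau$ need not be closed, and that the frame depends on the
way in which a tensor is approximated.

\end{document}
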